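# Higher groups of convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hepworth asked whether valuations on convex bodies have a $K$-theoretic interpretation, with his group of convex bodies as the zeroth term. We define such a $K$-theory and classify its continuous cocycles, which we call higher valuations. The main result extends Hadwiger's theorem to every level $n$. In dimension $d\geqslant 14n$, the higher valuations for the Euclidean group are described explicitly by finitely many types of tensor valuation, the Kähler differentials of $\mathbb R$, and the stable homology of the orthogonal group. For translations, and for rigid motions over a number field, we obtain classifications with no stable range. As an application, Zakharevich's Euclidean scissors congruence groups are uncountable in every even degree and every dimension $d\geqslant2$.

## 1. Introduction

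### Higher valuations

Let $V=\mathbb R^d$, and let $\mathcal K(V)$ be the space of convex bodies in $V$. Write $M$ for the Fréchet space of all continuous real valuations on $\mathcal K(V)$, with locally uniform convergence, and $\mathrm{Val}\subseteq M$ for the translation-invariant ones. The isometry group $E(d)$ acts on $M$, and Hadwiger's theorem says that the intrinsic volumes form a basis of $H^0(E(d);M)$. This paper is about the rest of the cohomology. Groups are always discrete when we take their homology or cohomology.

For a group $G$ of isometries, a *valuation of level $n$* is an $n$-cocycle of $G$ with values in $M$. Level $0$ gives the continuous $G$-invariant valuations. Level $1$ gives the families of continuous valuations $c(g;-)$ satisfying
$$c(gh;X)=c(g;X)+c(h;g^{-1}X).$$
These are invariants of symmetries: if a body is cut into pieces $X_i$ and reassembled into itself by motions $g_i$, then $\sum c(g_i;g_iX_i)$ is additive under composition. For interval exchanges this recovers the Sah–Arnoux–Fathi invariant.

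We topologise cochains by pointwise convergence in the group variables. The *$n$-th completed group of convex bodies* $\widehat K_n(V,G)$ is the continuous dual of the space of level $n$ valuations modulo coboundaries. Thus Hadwiger's theorem reads $\widehat K_0(V,E(d))\cong\mathbb R^{d+1}$.

To state its extension, put $O=\bigcup_d O(d)$ and $\Omega^j=\Omega^j_{\mathbb R/\mathbb Q}$. For a real vector space $A$, let $\mathcal W(A)$ be the free graded-commutative $\mathbb R$-algebra on
$$\bigoplus_{j\text{ odd}}\Omega^j\otimes\Lambda^2(A\oplus\mathbb R)\ \oplus\bigoplus_{j\geqslant2\text{ even}}\Omega^j\otimes \mathrm{Sym}^2(A\oplus\mathbb R),$$
with $\Omega^j$ in degree $j$. Decomposing into Schur functors defines graded vector spaces $\mathcal W_\lambda$ by
$$\mathcal W(A)=\bigoplus_\lambda \mathcal W_\lambda\otimes S_\lambda A.$$
Let $P_r$ consist of the empty partition and the partitions $(m,2,\dots,2)$ with $m\geqslant2$ and at most $r$ rows. The list of twos may be empty.

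**Theorem A.** *If $d\geqslant14n$, then*
$$\widehat K_n(V,E(d))\ \cong\ \bigoplus_{k=0}^d\ \bigoplus_{\lambda\in P_{\min(k,d-k)}}\big(H_*(O;\mathbb R)\otimes\mathcal W_\lambda\big)_n .$$
*The valuations of level $n$, modulo limits of coboundaries, form the full algebraic dual of this space.*

The summand $(k,\lambda)$ comes from the $k$-homogeneous tensor valuation of type $\lambda$, the empty partition corresponding to the $k$-th intrinsic volume. Only types with $|\lambda|\leqslant2n$ contribute. The case $n=0$ is Hadwiger's theorem. In their respective ranges the next two cases are
$$\widehat K_1(V,E(d))=0,\qquad \widehat K_2(V,E(d))\cong H_2(O;\mathbb R)^{\oplus(d+1)}\oplus(\Omega^2)^{\oplus(4d-4)}.$$

### The $K$-theory of convex bodies

Hepworth [He] introduced a Hausdorff topological abelian group $\mathcal{CB}(V,G)$ that receives the universal continuous $G$-invariant valuation. He asked for a $K$-theory that begins with this group and whose higher terms record symmetries of convex bodies, as Zakharevich's theory [Z] does for polytopes. In section 5 we define a spectrum $K(V,G)$ by cutting and pasting Boolean combinations of convex bodies. Let $C(V)$ be the abelian group spanned by their indicator functions.

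**Theorem B.** *The homology of $K(V,G)$ is $H_*(G;C(V))$. In particular there are natural maps $K_n(V,G)\to\widehat K_n(V,G)$, and each valuation of level $n$ defines a homomorphism $K_n(V,G)\to\mathbb R$. If $G$ contains all translations, then the largest Hausdorff quotient of $K_0(V,G)$ is $\mathcal{CB}(V,G)$.*

So higher valuations are the real cocycles on $K(V,G)$ that depend continuously on the body. We can also classify them for two other families of groups. Put
$$I=\ker(\mathbb R\otimes_{\mathbb Q}V\to V),$$
regarded as a real vector space through the left factor. A prime denotes a continuous dual.

**Theorem C.**

1. *For the translation group, $\widehat K_n(V,V)\cong\Lambda^nI\otimes \mathrm{Val}'$ for all $n$ and $d$.*
2. *Let $F\subset\mathbb R$ be a number field other than $\mathbb Q$, with $r_2$ complex places. Let $d\geqslant3$ and $G=F^d\rtimes SO(d,F)$. Then*
$$\sum_n\dim\widehat K_n(V,G)\,t^n=(d+1)\,(1+t^d)^{[F:\mathbb Q]-1}\,p_d(t)^{r_2},$$
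*where $p_d$ is the Poincaré polynomial of the manifold $SO(d)$.*

Higher valuations also give information about Zakharevich's groups $K_n(E^d)$ of Euclidean polytopes.

**Theorem D.** *For $d\geqslant2$ and $m\geqslant0$, both $K_{2m}(E^d)\otimes\mathbb Q$ and $K_{2m}(V,E(d))\otimes\mathbb Q$ surject onto $\Omega^{2m}$.*

Like Hadwiger's theorem, Theorems A and C concern continuous invariants. We do not compute the uncompleted groups $K_n(V,G)$, or their image in $\widehat K_n(V,G)$. The ring $H_*(O;\mathbb R)$ enters Theorem A as a coefficient ring, and is not known explicitly. For $d<14n$ we reduce the Euclidean problem to twisted homology of $O(d)$ (Theorem 6.1) but do not evaluate it.

### Uniform stability

The main technical result concerns the groups
$$\mathcal H_n(O(d);\Gamma)=\bigoplus_{p+q=n}H_p\big(O(d);\Lambda^qI\otimes\Gamma\big).$$
Let $S_{[\lambda]}V$ denote the space of traceless tensors in $S_\lambda V$.

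**Theorem E.** *Let $n\geqslant1$ and $\lambda\in P_i$. If $d\geqslant i+7n-2$, then*
$$\mathcal H_n(O(d);S_{[\lambda]}V)\cong\big(H_*(O;\mathbb R)\otimes\mathcal W_\lambda\big)_n.$$

The usual ranges for twisted homological stability grow with $|\lambda|$. They cannot give Theorem A, because $\mathrm{Val}$ contains representations with $|\lambda|$ arbitrarily large in each dimension $d\geqslant2$. We treat all these representations at once, by placing their homology in one algebra that has two stabilisation operators.

### Comparison with earlier work

Hadwiger's theorem has recently been extended to measurable valuations on polytopes [K1] and to the sphere [K2, WW]. These are results at level $0$, and we know of no earlier classification at positive levels.

Malkiewich [Ma] expressed the higher scissors congruence groups of polytopes as group homology and computed them for the line. Theorem B is a formal consequence of the homotopy orbit theorem of [BGMMZ]; for related constructions see [Le]. The trace maps of [BGMMZ] start from an invariant measure, whereas Theorem D uses a cocycle of valuations that are not themselves invariant.

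Kähler differentials appear in the twisted homology of orthogonal groups in the work of Cathelineau [Ca] and Dupont and Sah [DS]. The stable computation in section 3.2 follows the ideas of Djament and Vespa [DV, Dj]. Stability ranges independent of the coefficients were studied for other groups in [MPPR], and the bar spectral sequence that we use is that of [GKRW].

### Outline of the paper

Section 2 collects background. Section 3 proves Theorem E and involves no convexity. Section 4 localises continuous valuations and uses this to deal with translations. Section 5 constructs the $K$-theory and proves Theorems B and D, and section 6 proves Theorems A and C.

## 2. Valuations and homology

Unlabelled tensor, symmetric and exterior powers are taken over $\mathbb R$. We use the following facts about valuations.

1. (Groemer.) A continuous valuation with values in a Hausdorff topological vector space extends to a homomorphism on $C(V)$ [Sch, section 6.2]. We use the extension without comment.
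2. (McMullen.) The Banach space $\mathrm{Val}$ is the direct sum of its $k$-homogeneous parts $\mathrm{Val}_k$ for $0\leqslant k\leqslant d$ [Sch, section 6.3].
3. (Alesker, Bernig and Schuster [ABS].) Under $SO(d)$, the complexification of $\mathrm{Val}_k$ is multiplicity free. Its highest weights are those $\lambda$ for which $\lambda_j=0$ when $j>\min(k,d-k)$, no $|\lambda_j|$ equals $1$, and $|\lambda_2|\leqslant2$.

**Lemma 2.1.** *The irreducible $O(d)$-summands of $\mathrm{Val}_k$ are the $S_{[\lambda]}V$ with $\lambda\in P_{\min(k,d-k)}$, each occurring once.*

*Proof.* The space $\mathrm{Val}_k$ embeds equivariantly in the distributions on $(S^{d-1})^k$ [GW]. Any summand $S_{[\lambda]}V$ therefore occurs in $(\mathrm{Sym}\,V)^{\otimes k}$, and so $\lambda$ has at most $k$ rows. Mixed volumes with $d-k$ fixed smooth bodies span a dense subspace of $\mathrm{Val}_k$ [A1], and they are multilinear in the $d-k$ support functions. So $\lambda$ also has at most $d-k$ rows. A representation $S_{[\lambda]}V$ with at most $d/2$ rows is determined by its restriction to $SO(d)$, and fact (3) finishes the proof. ∎

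**Definition 2.2.** Let a group $G$ act by continuous operators on a Fréchet space $W$. We write $\overline H_n(G;W')$ for the quotient of $H_n(G;W')$ by the classes that pair to zero with all of $H^n(G;W)$.

The continuous dual of the cochain space $\prod_{G^n}W$ is the chain space $\bigoplus_{G^n}W'$. By the Hahn–Banach theorem, any continuous functional on cocycles is given by a chain, and it kills the coboundaries exactly when that chain is a cycle. Hence
$$\widehat K_n(V,G)=\overline H_n(G;M').$$
For the same reason, a cocycle annihilates $\widehat K_n(V,G)$ if and only if it is a limit of coboundaries.

## 3. Twisted homology of orthogonal groups

Theorem E is the combination of the two propositions below. We allow $V=\mathbb R^\infty$ when the group is $O$, and write $I(V)$ when $V$ varies. We regard $\Lambda^*I$ as a chain complex with zero differential, so that $\mathcal H_*$ is homology with coefficients in $\Lambda^*I\otimes\Gamma$.

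**Proposition 3.1 (Stability).** *Let $n\geqslant1$, $\lambda\in P_i$ and $d\geqslant i+7n-2$. Then*
$$\mathcal H_n(O(d);S_{[\lambda]}\mathbb R^d)\longrightarrow\mathcal H_n(O(d+1);S_{[\lambda]}\mathbb R^{d+1})$$
*is an isomorphism.*

**Proposition 3.2 (The stable value).** *For every partition $\lambda$,*
$$\mathcal H_*(O;S_{[\lambda]}\mathbb R^\infty)\cong H_*(O;\mathbb R)\otimes\mathcal W_\lambda.$$

Finite-dimensional continuous representations of $O(d)$ are semisimple, so $\mathcal H_n(O(d);-)$ is exact on them. Both proofs use this to pass to traceless tensors.

### 3.1. Stability

Define
$$\mathbf H_n=\bigoplus_{d\geqslant0}\mathcal H_n\big(O(d);\ \mathrm{Sym}\,\mathbb R^d\otimes\Lambda\mathbb R^d\otimes\Lambda\mathbb R^d\big),\qquad \mathbf H=\bigoplus_n\mathbf H_n .$$
The coefficient functor, including the factor $\Lambda^*I$, takes direct sums to tensor products. Block sum therefore makes $\mathbf H$ an algebra, augmented by its $d=0$ part $\mathbb R$. It is commutative up to the usual signs, because two blocks are exchanged by an inner automorphism.

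We call $n$ the *level*. A class has *bidegree* $(i,d-i)$ if it has degree $i$ in the first factor $\Lambda\mathbb R^d$. Put $R=\mathbf H_0$. The $d=1$ part of $R$ contains the central elements
$$\sigma=[1\otimes1\otimes1],\qquad\tau=[1\otimes e_1\otimes e_1],$$
of bidegrees $(0,1)$ and $(1,0)$. Multiplication by $\sigma$ is the usual stabilisation map.

**Definition 3.3.** An $\mathbb N^2$-graded $R$-module is *$b$-stable* if multiplication by $\sigma$ is bijective from bidegree $(i,j)$ whenever $j\geqslant b$, and multiplication by $\tau$ is bijective from $(i,j)$ whenever $i\geqslant b$. We write $[b]$ for the set of bidegrees with $i,j\leqslant b$.

Three properties are immediate.

- Direct sums, kernels and cokernels preserve $b$-stability.
- A $b$-stable module is generated in $[b]$.
- Shifting a $b$-stable module by a bidegree in $[a]$ gives an $(a+b)$-stable module.

**Lemma 3.4.** *The module $R$ is $1$-stable.*

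*Proof.* The graded dual of the part of bidegree $(i,d-i)$ is the space of $O(d)$-equivariant polynomial maps $V\to\mathrm{Hom}(\Lambda^iV,\Lambda V)$. By the first fundamental theorem of invariant theory, it is spanned over $\mathbb R[|x|^2]$ by
$$1,\quad \varepsilon_x,\quad \iota_x,\quad \varepsilon_x\iota_x,$$
where $\varepsilon_x$ and $\iota_x$ are exterior and interior multiplication. If $1\leqslant i\leqslant d-1$ these form a basis. If $i=0$ and $d\geqslant1$ the first two form a basis. The dual of $\sigma$ is restriction to a hyperplane, which preserves these bases. This proves the claim for $\sigma$.

Applying the Hodge star to both exterior factors is $O(d)$-equivariant. It swaps the entries of the bidegree and, up to sign, swaps $\sigma$ with $\tau$. The claim for $\tau$ follows. ∎

**Lemma 3.5.** *For each bidegree $(i,d-i)$ with $d\geqslant1$ there is a spectral sequence*
$$E^2_{p,q}=\mathrm{Tor}^{\mathbf H}_{p,q}(\mathbb R,\mathbb R),$$
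*where $q$ is the level. It is concentrated in $p\geqslant1$, and $E^\infty_{p,q}=0$ when $p+q<d$.*

*Proof.* Let $T_p$ be the vector space on the ordered orthogonal decompositions of $\mathbb R^d$ into $p$ nonzero subspaces. The differential is the alternating sum of the ways of merging two neighbours. Taking partial sums identifies $T_*$ with the augmented chain complex of the Tits building, shifted by two. By the Solomon–Tits theorem its homology lies in degree $d$.

Now take the homology of $O(d)$ with coefficients in the tensor product of $T_*$ with the coefficients defining $\mathbf H$. This vanishes in degrees below $d$. Filter by $p$. Shapiro's lemma and the Künneth theorem identify the $E^1$-page with the reduced bar complex of $\mathbf H$. ∎

**Lemma 3.6.** *For $n\geqslant1$, the module $\mathbf H_n$ is $(7n-2)$-stable.*

*Proof.* Assume the claim for smaller positive levels, and let $\mathbf B=\mathbf H/\mathbf H_{\geqslant n}$. Define
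$$w(0)=0,\qquad w(q)=7q-3\quad(0<q<n),\qquad w(n)=7n-6 .$$
Then $\mathbf B_q$ is $(1+w(q))$-stable for all $q\leqslant n$. Also $w(q)+w(q')\leqslant w(q+q')$ whenever $q+q'\leqslant n$.

We first claim that
$$\mathrm{Tor}^{\mathbf B}_{p,q}(\mathbb R,\mathbb R)\text{ is concentrated in }[p+w(q)]\quad\text{for }q\leqslant n. \tag{1}$$
To see this, build a free resolution of $\mathbb R$. The first syzygy is the augmentation ideal, whose level $q$ part is $(1+w(q))$-stable. Suppose that the $p$-th syzygy is $(p+w(q))$-stable at each level $q\leqslant n$. Choose its level $q$ generators in $[p+w(q)]$. By the inequality for $w$, the free $\mathbf B$-module on these generators is $(p+1+w(q))$-stable at each level $q\leqslant n$. The same then holds for the next syzygy. This proves (1).

Next we claim that $\mathrm{Tor}^{\mathbf H}_{p,n}(\mathbb R,\mathbb R)$ is concentrated in $[7n-3]$ for $p=1,2$. Consider Lemma 3.5 in a bidegree outside this set. Then $d>7n-3\geqslant p+n$, so $E^\infty_{p,n}=0$. No differential $d^r$ with $r\geqslant2$ leaves $E^r_{p,n}$, since $p\leqslant2$. The incoming differentials start at $(p+r,n-r+1)$. In levels below $n$ the Tor groups of $\mathbf H$ and $\mathbf B$ agree, and
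$$p+r+w(n-r+1)\leqslant7n-3\qquad(2\leqslant r\leqslant n+1).$$
So the sources vanish by (1), and the second claim follows.

Finally compare the reduced bar complexes of $\mathbf H$ and $\mathbf B$ at level $n$. The kernel of the projection is spanned by words having one letter in $\mathbf H_n$ and all other letters in $R$. This is a two-sided bar complex, so there are exact sequences
$$\mathrm{Tor}^{\mathbf B}_{p+1,n}(\mathbb R,\mathbb R)\longrightarrow \mathrm{Tor}^{R\otimes R^{\mathrm{op}}}_{p-1}(\mathbb R,\mathbf H_n)\longrightarrow\mathrm{Tor}^{\mathbf H}_{p,n}(\mathbb R,\mathbb R).$$
For $p=1,2$ both outer terms are concentrated in $[7n-3]$. Thus the bimodule $\mathbf H_n$ has a presentation with generators and relations in $[7n-3]$. Identifying the left and right actions, with their signs, turns this into a presentation as a left $R$-module in the same bidegrees. By Lemma 3.4, $\mathbf H_n$ is then the cokernel of a map between $(7n-2)$-stable modules. ∎

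*Proof of Proposition 3.1.* For the empty partition this is part of Lemma 3.6. Otherwise we may assume that $\lambda=(m,2,\dots,2)$ has exactly $i$ rows. By Pieri's rule, $S_\lambda V$ is a natural summand of $\mathrm{Sym}^{m-2}V\otimes\Lambda^iV\otimes\Lambda^iV$. Each contraction maps it to a space $\mathrm{Sym}^aV\otimes\Lambda^bV\otimes\Lambda^cV$ with $b\leqslant i$, and commutes with the inclusion $\mathbb R^d\subset\mathbb R^{d+1}$. By Lemma 3.6, stabilisation is an isomorphism on $\mathcal H_n$ for the source and for every target. By exactness it is an isomorphism for the joint kernel $S_{[\lambda]}V$. ∎

### 3.2. The stable value

In this subsection $V=\mathbb R^\infty$. A *matching* is a partition of $\{1,\dots,r\}$ into pairs.

**Lemma 3.7.** *The map given by inner products,*
$$V^{\otimes_{\mathbb Q}r}\longrightarrow\bigoplus_{\text{matchings}}\mathbb R^{\otimes_{\mathbb Q}\,r/2},$$
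*induces an isomorphism on $H_*(O;-)$. Here $O$ acts trivially on the target, which is zero when $r$ is odd.*

*Proof.* Let $N_\bullet$ be the nerve of the additive group $\mathbb R^r$, a simplicial vector space. Then $X_\bullet=V\otimes N_\bullet$ is the nerve of $V^r$. Taking Gram matrices gives a simplicial map $X_\bullet\to Y_\bullet$, where $Y_p$ is the set of positive semidefinite elements of $\mathrm{Sym}^2N_p$.

The fibres of $X_p\to Y_p$ are the $O$-orbits. Their stabilisers have the form $O(U^\perp)$ with $U$ finite-dimensional. The inclusion $O(U^\perp)\subset O$ is a homology isomorphism. Indeed, any finite subset of $O$ can be conjugated into $O(U^\perp)$ by an element that centralises any given finite subset of $O(U^\perp)$. Consequently the map of homotopy orbits
$$X_{hO}\longrightarrow Y\times BO$$
is a homology isomorphism in each simplicial degree, and hence is a homology isomorphism.

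Since $Y$ is a connected simplicial commutative monoid, it has the same homology as its group completion $\mathrm{Sym}^2N_\bullet$ [Q]. By the Eilenberg–Zilber theorem the latter is a $K(\Lambda^2\mathbb R^r,2)$. Therefore
$$H_*(X;\mathbb Q)=\Lambda^*_{\mathbb Q}(V^r),\qquad H_*(Y;\mathbb Q)=\mathrm{Sym}_{\mathbb Q}(\Lambda^2\mathbb R^r).$$

Everything is equivariant for $(\mathbb Q^\times)^r$. The parts of weight $(1,\dots,1)$ in these two spaces lie in degree $r$, and they are the source and target in the statement. In this weight, both homotopy orbit spectral sequences have a single row. So the induced map between those parts is an isomorphism on $H_*(O;-)$.

It remains to identify that map. Let $v$ and $w$ lie in two different factors of $V^r$. In the corresponding off-diagonal block of $\mathrm{Sym}^2N_\bullet$, the cycle $[v|w]-[w|v]$ goes to $\langle v,w\rangle$ times the shuffle product of the two generators. The map $H_*(X)\to H_*(Y)$ preserves coproducts. Its component at each matching is therefore the product of the inner products, up to a nonzero rational constant. ∎

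*Proof of Proposition 3.2.* Put $\mathbb R^e=\mathbb R\otimes_{\mathbb Q}\mathbb R$, and let $J$ be the kernel of multiplication $\mathbb R^e\to\mathbb R$. For an $\mathbb R^e$-module $B$, let $B(V)$ be the tensor product of $B$ with $V$ over the second copy of $\mathbb R$, regarded as a vector space over the first. Then $\mathbb R(V)=V$ and $J(V)=I$.

Let $B_1,\dots,B_r$ have free resolutions $Q_1,\dots,Q_r$. There are chain maps
$$\bigotimes_a B_a(V)\longleftarrow\bigotimes_a Q_a(V)\longrightarrow\bigoplus_{\text{matchings}}\ \bigotimes_{\{a,b\}}Q_a\otimes_{\mathbb R^e}Q_b .$$
The first is a quasi-isomorphism. The second is given by inner products, and induces an isomorphism on $H_*(O;-)$ by Lemma 3.7 applied to each term. Hence
$$H_*\Big(O;\bigotimes_aB_a(V)\Big)\cong H_*(O;\mathbb R)\otimes\bigoplus_{\text{matchings}}\ \bigotimes_{\{a,b\}}\mathrm{Tor}^{\mathbb R^e}_*(B_a,B_b), \tag{2}$$
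compatibly with permutations of the factors.

Take every $B_a$ to be the graded module $B=J[1]\oplus A$, where $\mathbb R^e$ acts on the real vector space $A$ through multiplication. Pass to $\Sigma_r$-coinvariants and sum over $r$. This gives
$$\mathcal H_*(O;\mathrm{Sym}(V\otimes A))\cong H_*(O;\mathbb R)\otimes\mathrm{Sym}\big(\mathrm{Tor}^{\mathbb R^e}_*(B,B)_{\Sigma_2}\big),$$
with the last symmetric algebra taken in the graded sense.

By the Hochschild–Kostant–Rosenberg theorem $\mathrm{Tor}_j^{\mathbb R^e}(\mathbb R,\mathbb R)=\Omega^j$, and the swap acts by $(-1)^j$. Choose a free resolution $Q$ of $\mathbb R$ whose degree zero term is $\mathbb R^e$, so that $Q/\mathbb R^e$ resolves $J[1]$. Then $\mathrm{Tor}_*(B,B)_{\Sigma_2}$ has three parts.

- Two copies of $A$ give $\Omega^j\otimes\mathrm{Sym}^2A$ for even $j\geqslant0$, and $\Omega^j\otimes\Lambda^2A$ for odd $j$.
- One copy each of $A$ and $J[1]$ gives $\Omega^j\otimes A$ for $j\geqslant1$.
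- Two copies of $J[1]$ give $\Omega^j$ for even $j\geqslant2$. This follows from the exact sequence
$$0\to Q\to\mathrm{Sym}^2_{\mathbb R^e}Q\to\mathrm{Sym}^2_{\mathbb R^e}(Q/\mathbb R^e)\to0.$$

Together these are the generators of $\mathcal W(A)$, plus one copy of $\mathrm{Sym}^2A$ in degree zero.

Now suppose that $B_a=B_b=\mathbb R$ in (2). Contraction of these two factors is covered by the chain map $Q(V)\otimes Q(V)\to Q\otimes_{\mathbb R^e}Q\to\mathbb R$. On the right of (2) it therefore projects onto the terms in which $a$ is matched with $b$ through $\mathrm{Tor}_0$. So passing to the joint kernel of all contractions removes exactly the extra generators $\mathrm{Sym}^2A$.

The traceless part of $\mathrm{Sym}(V\otimes A)$ is $\bigoplus_\lambda S_{[\lambda]}V\otimes S_\lambda A$. By exactness,
$$\bigoplus_\lambda\mathcal H_*(O;S_{[\lambda]}V)\otimes S_\lambda A\cong H_*(O;\mathbb R)\otimes\mathcal W(A),$$
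naturally in $A$. Comparing coefficients of $S_\lambda A$ completes the proof. ∎

## 4. Localising continuous valuations

In this section we replace $M$ by a space of functions with values in $\mathrm{Val}$. The group $E(d)$ acts on functions $f\colon V\to M$ by $(gf)(x)=g\cdot f(g^{-1}x)$.

Let $L=\mathbb Z^d$. Throughout the section, $G$ is a group of isometries whose subgroup $T$ of translations contains $L$ and $\alpha L$, for some algebraic irrational $\alpha$.

**Theorem 4.1.** *There is a continuous $E(d)$-equivariant map $\Psi\colon C^\infty(V,\mathrm{Val})\to M$ that induces isomorphisms*
$$\widehat K_n(V,G)\cong\overline H_n\big(G;C^\infty(V,\mathrm{Val})'\big).$$

The map is a weighted kinematic integral. It plays the part that Alesker's partitions of unity [A2] play for smooth valuations.

**Lemma 4.2.** *Let $Z=[0,1)^d$, and let $d\vartheta$ be the Haar probability measure on $O(d)$. The formula*
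$$\Psi(f)(X)=\int_{O(d)}\int_V f(x)\big(X\cap(x+\vartheta Z)\big)\,dx\,d\vartheta$$
*defines a continuous $E(d)$-equivariant map $\Psi\colon C^0(V,M)\to M$. It sends the constant function with value $\varphi$ to $\varphi$.*

*Proof.* The indicator function of $Z$ is a signed sum of those of $2^d$ closed faces $Z'$ of the unit cube. Consider one term $f(x)(X\cap(x+\vartheta Z'))$.

If $x\notin X-\vartheta Z'$, then the intersection is empty, and it stays empty under small perturbations. If $x$ is interior to $X-\vartheta Z'$, then the two bodies cannot be separated by a hyperplane, and their intersection varies continuously [Sch, Theorem 1.8.10]. So the term is continuous in $(X,x,\vartheta)$ except where $x$ lies on the boundary of $X-\vartheta Z'$. For fixed $X$ this is a null set.

When $X$ lies in a fixed ball, the term has bounded support in $x$ and is bounded by a continuous seminorm of $f$. By dominated convergence $\Psi(f)$ is continuous in $X$, and the same bound shows that $\Psi$ is continuous. The integrand is a valuation in $X$, hence so is $\Psi(f)$. Equivariance is a change of variables.

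Finally, the translates of $Z$ by $L$ partition $V$. Thus
$$\int_V\varphi(X\cap(x+Z))\,dx=\int_Z\sum_{z\in L}\varphi(X\cap(x+z+Z))\,dx=\varphi(X),$$
and the same calculation applies to each $\vartheta Z$. ∎

Call a Fréchet representation of $V$ *soft* if it is an equivariant continuous retract of $C^\infty(V,E)$ for some Fréchet space $E$, where $V$ acts on the variable alone. Certainly $C^\infty(V,\mathrm{Val})$ is soft.

The space $M^\infty$ of smooth vectors for the translation action on $M$ is also soft. Indeed, $\varphi\mapsto(x\mapsto(-x)\cdot\varphi)$ embeds $M$ in $C^0(V,M)$, equivariantly for the action on the variable alone. The map $f\mapsto\Psi(x\mapsto x\cdot f(x))$ is an equivariant left inverse. Passing to smooth vectors gives the retraction.

The small divisor argument in the next lemma goes back to Meisters [Me].

**Lemma 4.3.** *If $W$ is soft, then the natural maps*
$$H^*(T/L;W^V)\to H^*(T;W),\qquad H_*(T;W')\to H_*(T/L;(W^V)')$$
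*are isomorphisms.*

*Proof.* By naturality we may take $W=C^\infty(V,E)$. Choose a compactly supported smooth function $\chi$ whose $L$-translates sum to $1$. The map $(f_z)\mapsto\sum_z\chi(\cdot-z)f_z$ exhibits $W$ as a continuous retract of the coinduced module $\prod_LW$. Dually, $W'$ is a retract of the induced module $\bigoplus_LW'$. Thus $H^*(L;W)$ and $H_*(L;W')$ are concentrated in degree zero, where they are $W^L$ and $(W^L)'$.

We may therefore replace $T$ by $T/L$, and $W$ by
$$W^L=C^\infty(V/L,E)=E\oplus W_0,$$
where $W_0$ consists of the functions of mean zero. The element
$$\Delta=\sum_{j=1}^d\big(2-[\alpha e_j]-[-\alpha e_j]\big)$$
of the group ring is central and has augmentation zero, so it acts as zero on homology and cohomology. It multiplies the Fourier coefficient at $\xi\in\mathbb Z^d\setminus\{0\}$ by $4\sum_j\sin^2(\pi\alpha\xi_j)$. By Liouville's inequality this is at least $c|\xi|^{-N}$, for some $c,N>0$. So $\Delta$ is a topological automorphism of $W_0$. Hence $H^*(T/L;W_0)$ and $H_*(T/L;W_0')$ vanish. ∎

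**Corollary 4.4.** *Let $I_T=\ker(\mathbb R\otimes_{\mathbb Z}T\to V)$ and $W=C^\infty(V,E)$. Restriction to constant functions identifies $H_q(T;W')$ with the subspace*
$$\Lambda^qI_T\otimes E'\ \subseteq\ \Lambda^q(\mathbb R\otimes_{\mathbb Z}T)\otimes E'=H_q(T;E').$$

*Proof.* For a linear form $\xi$ on $V$ and $e\in E$, the cocycle $t\mapsto\xi(t)e$ is the coboundary of the function $x\mapsto-\xi(x)e$. So its cup products with classes in $H^{q-1}(T;\mathbb R)$ annihilate the image of $H_q(T;W')$. This puts the image inside $\Lambda^qI_T\otimes E'$.

Since $\mathbb R\otimes_{\mathbb Z} T=I_T\oplus(\mathbb R\otimes_{\mathbb Z} L)$, that subspace maps isomorphically to $H_q(T/L;E')$. So does $H_q(T;W')$, by Lemma 4.3. ∎

*Proof of Theorem 4.1.* Consider any continuous $E(d)$-equivariant map between soft representations that is a topological isomorphism on $V$-invariants. By Lemma 4.3 and the Hochschild–Serre spectral sequence, it induces isomorphisms on the cohomology of $G$, and on the homology of $G$ with dual coefficients. It therefore induces isomorphisms on $\overline H_*$. This applies to $\Psi\colon C^\infty(V,\mathrm{Val})\to M^\infty$.

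It remains to treat the inclusion $j\colon M^\infty\to M$. Let $A_\epsilon\colon M\to M^\infty$ be convolution with a radial mollifier supported in the ball of radius $\epsilon$. This is $E(d)$-equivariant and fixes $\mathrm{Val}$. The previous paragraph applies to $A_\epsilon j$, so
$$j'_*\colon H_n(G;M')\to H_n(G;(M^\infty)')$$
is surjective. Every cocycle $c$ with values in $M$ is the limit of the cocycles $A_\epsilon c$. So a class $z$ is annihilated by all cocycles if and only if $j'_*z$ is. Thus $j$ induces an isomorphism on $\overline H_n$. ∎

## 5. The $K$-theory of convex bodies

Let $\mathcal B$ be the smallest family of subsets of $V$ that contains the convex bodies and is closed under finite unions and differences. An intersection of convex bodies is a convex body or empty, so $C(V)$ is spanned by the indicator functions of convex bodies alone.

**Definition 5.1.** Form an assembler [Z] whose objects are the members of $\mathcal B$, with the empty set initial. A morphism from a nonempty $X$ to $Y$ is an element $g\in G$ with $gX\subseteq Y$. The topology is generated by the finite jointly surjective families. We write $K(V,G)$ for its $K$-theory spectrum and $K_n(V,G)$ for the homotopy groups. We give $K_0(V,G)$ the finest group topology for which $\mathcal K(V)\to K_0(V,G)$ is continuous.

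As for any assembler, the cut-and-paste symmetries of an object $X$ form a group, and there is a map $B\mathrm{Aut}(X)\to\Omega^\infty K(V,G)$ [KLMMS]. By Theorem B, higher valuations give characteristic classes for these groups.

*Proof of Theorem B.* The family $\mathcal B$ is the filtered union of its finite Boolean subrings. By dévissage [Z, Theorem B], the $K$-theory of each of these is a wedge of sphere spectra indexed by its atoms. So the homology of $K(V,1)$ is $C(V)$, concentrated in degree zero.

The homotopy orbit theorem [BGMMZ] gives $K(V,G)\simeq K(V,1)_{hG}$. The homology of $K(V,G)$ is therefore $H_*(G;C(V))$. In particular
$$K_0(V,G)=C(V)_G,\qquad K_n(V,G)\otimes_{\mathbb Z}\mathbb Q=H_n(G;C(V))\otimes_{\mathbb Z}\mathbb Q.$$
Groemer's theorem gives an equivariant evaluation map $C(V)\to M'$. Combining it with the Hurewicz map gives $K_n(V,G)\to\widehat K_n(V,G)$.

Suppose that $G$ contains all translations, and let $A$ be a Hausdorff topological abelian group. Continuous homomorphisms $K_0(V,G)\to A$ correspond to those continuous $G$-invariant valuations that extend additively to $C(V)$. By [He, Theorem A], any continuous $G$-invariant valuation is a constant plus a valuation that factors through a Hausdorff topological vector space. The constant extends by the Euler characteristic, and the other part extends by Groemer's theorem. So the largest Hausdorff quotient of $K_0(V,G)$ has the universal property of $\mathcal{CB}(V,G)$. ∎

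**Example 5.2 (Symmetries of balls).** A ball centred at the origin is fixed by $O(d)$, and so gives a map $H_n(O(d);\mathbb Z)\to H_n(E(d);C(V))$. We can pair its image with products of an intrinsic volume and a cocycle pulled back from $O(d)$. Using $d+1$ different radii and a Vandermonde determinant, we see that the real span of the image of $K_n(V,E(d))$ in $\widehat K_n(V,E(d))$ contains a copy of $H_n(O(d);\mathbb R)^{\oplus(d+1)}$.

*Proof of Theorem D.* For a motion $g(x)=Ax+t$, apply $\mathrm d\colon\mathbb R\to\Omega^1$ to the entries of $A$ and $t$, and set
$$\theta(g)(x)=(\mathrm dA)A^{-1}(x-t)+\mathrm dt .$$
This is the affine vector field $(\mathrm dg)g^{-1}$, with coefficients in $\Omega^1$. The Leibniz rule gives $\theta(gh)=\theta(g)+g_*\theta(h)$.

Using the pointwise inner product of vector fields and the wedge product of forms, we obtain a $2$-cocycle $\kappa=\theta\cup\theta$. Its values are polynomial functions on $V$ with coefficients in $\Omega^2$. Put $n=2m$ and define
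$$c(g_1,\dots,g_n;X)=\int_X\kappa^m(g_1,\dots,g_n)(x)\,dx\ \in\Omega^n.$$
This cocycle gives a homomorphism $H_n(E(d);C(V))\to\Omega^n$.

It also gives a homomorphism $H_n(E(d);\mathrm{Pt})\to\Omega^n$, where $\mathrm{Pt}$ is spanned by the indicator functions of polytopes, taken modulo null sets. Rationally this homology group is $K_n(E^d)$ [Ma, BGMMZ]. It suffices to find polytopal cycles whose values generate $\Omega^n$.

Fix a box $B\subset\mathbb R^{d-1}$. For $t>0$ let $f_t$ be the indicator function of $[0,t)\times B$, and let $[t]$ denote translation by $te_1$. Then
$$([s]-1)f_t=f_{s+t}-f_s-f_t=([t]-1)f_s.$$
Let $\mathbb Z^{n+1}$, with basis $u_0,\dots,u_n$, act through $[t_0],\dots,[t_n]$. The identity above shows that
$$z=\sum_i(-1)^if_{t_i}\otimes u_0\wedge\cdots\widehat{u_i}\cdots\wedge u_n$$
is a cycle in the Koszul complex.

On translations along $e_1$ we have $c(s_1,\dots,s_n;X)=\mathrm{vol}(X)\,\mathrm ds_1\wedge\dots\wedge\mathrm ds_n$. Taking $t_0=1$, so that $\mathrm dt_0=0$, gives
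$$c(z)=\pm\, n!\,\mathrm{vol}(B)\,\mathrm dt_1\wedge\dots\wedge\mathrm dt_n .$$
Since $d\geqslant2$, the volume of $B$ is an arbitrary positive number. These elements generate $\Omega^n$. ∎

## 6. The structure of the higher groups

We now combine sections 3 and 4. Let $F\subseteq\mathbb R$ be a subfield containing an algebraic irrational, let $H\subseteq O(d,F)$ be a subgroup, and let $G=T\rtimes H$ with $T=F^d$. We extend our earlier notation by setting
$$\mathcal H_n(H;\Gamma)=\bigoplus_{p+q=n}H_p(H;\Lambda^qI_T\otimes\Gamma).$$

**Theorem 6.1.** *For all $n$ and $d$ there is an injection*
$$\widehat K_n(V,G)\longrightarrow\prod_{k=0}^d\ \prod_{\lambda\in P_{\min(k,d-k)}}\mathcal H_n(H;S_{[\lambda]}V)$$
*whose image contains the direct sum. Every linear functional on one of the factors is given by a valuation of level $n$.*

*Proof.* Let $\Gamma$ run over the irreducible $O(d)$-summands of the $\mathrm{Val}_k$, as listed in Lemma 2.1, and put $W_\Gamma=C^\infty(V,\Gamma)$. By the Peter–Weyl theorem there are mutually annihilating equivariant projections $\mathrm{Val}\to\Gamma$. Moreover, a bounded sequence of finite linear combinations of them converges strongly to the identity.

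These operators act on $C^\infty(V,\mathrm{Val})$, commute with $G$, and converge strongly there too. So every cocycle is a limit of finite sums of cocycles with values in the $W_\Gamma$. Together with Theorem 4.1, this gives an injection
$$\widehat K_n(V,G)\to\prod_\Gamma\overline H_n(G;W_\Gamma').$$
Its image contains the direct sum, because each $W_\Gamma$ is a direct summand.

Since $\Gamma$ is finite-dimensional, Lemma 4.3 shows that $H^*(T;W_\Gamma)$ is the algebraic dual of $H_*(T;W_\Gamma')$. In other words, the map from $W_\Gamma$ to the algebraic dual of $W_\Gamma'$ is an isomorphism on the cohomology of $T$. It is then an isomorphism on the cohomology of $G$. Thus every linear functional on $H_n(G;W_\Gamma')$ comes from a cocycle, and $\overline H_n(G;W_\Gamma')=H_n(G;W_\Gamma')$. Applying $\Psi$ to such a cocycle gives the required valuation of level $n$.

By Corollary 4.4 and the self-duality of $\Gamma$, the Hochschild–Serre spectral sequence reads
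$$E^2_{p,q}=H_p(H;\Lambda^qI_T\otimes\Gamma)\ \Longrightarrow\ H_{p+q}(G;W_\Gamma').$$
Dilation of $V$ by $2$ acts compatibly on $G$ and on $W_\Gamma'$, where we let it act trivially on $\Gamma$. It acts on row $q$ by $2^q$. So all differentials vanish, and the abutment is $\mathcal H_*(H;\Gamma)$. ∎

*Proof of Theorem A.* Apply Theorem 6.1 with $F=\mathbb R$ and $H=O(d)$. If $n=0$, only the trivial representations contribute, and they give $\mathbb R^{d+1}$.

Suppose that $n\geqslant1$. Every partition that occurs has $i\leqslant d/2$ rows, so $d-i\geqslant7n$. By Theorem E, the factor indexed by $(k,\lambda)$ is $(H_*(O;\mathbb R)\otimes\mathcal W_\lambda)_n$. Each generator of $\mathcal W(A)$ has positive degree and is at most quadratic in $A$. So this factor vanishes unless $|\lambda|\leqslant2n$.

Only finitely many factors remain, and the injection of Theorem 6.1 is therefore an isomorphism. Every linear functional on it comes from a valuation of level $n$. By section 2, that valuation is unique up to a limit of coboundaries. ∎

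**Example 6.2 (Levels one and two).** Put $U=\Lambda^2A\oplus A$. In degree $1$ the algebra $\mathcal W(A)$ is $\Omega^1\otimes U$. This involves only the partitions $(1,1)$ and $(1)$, neither of which lies in any $P_r$. Since $H_1(O;\mathbb R)=0$, we obtain $\widehat K_1=0$.

In degree $2$ the algebra is
$$\big(\Omega^2\otimes\mathrm{Sym}^2U\big)\oplus\big(\mathrm{Sym}^2\Omega^1\otimes\Lambda^2U\big)\oplus\big(\Omega^2\otimes\mathrm{Sym}^2(A\oplus\mathbb R)\big).$$
The partitions from $\bigcup_r P_r$ that occur are $\varnothing$, $(2)$ and $(2,2)$. They carry one, two and one copies of $\Omega^2$, and are available for $d+1$, $d-1$ and $d-3$ values of $k$ respectively. This gives the $4d-4$ copies stated in the introduction.

*Proof of Theorem C.* For (1), take $G=T=V$. Corollary 4.4 identifies $H_n(V;C^\infty(V,\mathrm{Val})')$ with $\Lambda^nI\otimes\mathrm{Val}'$. Alternating $\mathbb Q$-multilinear maps $V^n\to\mathrm{Val}$ are cocycles, and they separate the points of this space. Theorem 4.1 now gives the result.

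For (2), put $H=SO(d,F)$ and
$$H_\infty=SO(d,F\otimes_{\mathbb Q}\mathbb R)=SO(d)^{r_1}\times SO(d,\mathbb C)^{r_2},$$
where $r_1$ is the number of real places. We use the following theorem [BW, Chapter XIII, §3]; see also [BFG, BY]. Let $\mathbf G$ be a simply connected semisimple anisotropic group over $F$, and let $E$ be a finite-dimensional algebraic representation of $\mathbf G_\infty=\mathbf G(F\otimes_{\mathbb Q}\mathbb R)$. Then restriction from continuous cohomology gives
$$H^*(\mathbf G(F);E)\cong H^*_{\mathrm{ct}}(\mathbf G_\infty;\mathbb R)\otimes E^{\mathbf G_\infty}.$$

Take $\mathbf G=\mathrm{Spin}(d)$. The map $\mathbf G(F)\to H$ has finite kernel, and its cokernel is abelian of exponent at most two. The cokernel acts trivially on the displayed groups, because $H_\infty$ is connected. So the same formula holds for $H$ and $H_\infty$. By van Est's theorem, $H^*_{\mathrm{ct}}(H_\infty;\mathbb R)$ has Poincaré polynomial $p_d(t)^{r_2}$.

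Apply the dual statement to $E=\Lambda^*I_T\otimes S_{[\lambda]}V$. The complexification of $I_T$ is a sum of copies of $\mathbb C^d$, one for each embedding of $F$ other than the given one. The factor of $H_\infty$ belonging to the given embedding acts only on $S_{[\lambda]}V$. It has nonzero invariants only when $\lambda=\varnothing$, which leaves $d+1$ factors in Theorem 6.1. Each remaining embedding contributes $(\Lambda^*\mathbb C^d)^{SO(d,\mathbb C)}$, whose Poincaré polynomial is $1+t^d$. Multiplying these contributions gives the formula. ∎
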